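\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fq}{\mathbb{F}_q^{\times}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\title{Products of two primes in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

The least prime in a reduced class modulo $q$ is expected to be $O_\eps(q^{1+\eps})$, and the generalized Riemann hypothesis (GRH) gives $O_\eps(q^{2+\eps})$. One can approach these bounds by asking for less than a prime. Ford and Radziwi\l\l{} \cite{FR} prescribed only the parity of the number $\Omega(n)$ of prime factors, and found both parities below $q^{5/2+\eps}$ in every reduced class modulo a large prime $q$. Matom\"aki and Ter\"av\"ainen \cite{MT2} lowered this to $q^{2+\eps}$, for all moduli.

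The next step towards primes is to prescribe $\Omega(n)$ itself. OpenAI \cite{OAI} has recently shown that Dirichlet $L$-functions do not vanish in $\Re s>7/8$. Given such a half-plane, three prime factors present little difficulty: every reduced class contains some $p_1p_2p_3$ with $p_1,p_2\le q$ and $p_3\le(\log q)^{O(1)}$, see \cite[Theorem 1.3]{BS}. Two prime factors are much harder. Erd\H{o}s, Odlyzko and S\'ark\"ozy \cite{EOS} conjectured that every reduced class modulo a large prime $q$ contains some $p_1p_2$ with $p_1,p_2\le q$. This is open even on GRH, which yields $p_1,p_2\le q^{1+\eps}$ by a theorem of Tur\'an \cite{Turan}. We come within $0.02$ of the conjectured exponent.

\begin{theorem}\label{thm:main}
Let $q$ be a sufficiently large prime and let $(a,q)=1$. Then there are primes $p_1,p_2\le q^{51/50}$ with $p_1p_2\equiv a \pmod q$. In particular, the least $n\equiv a\pmod q$ with $\Omega(n)=2$ is at most $q^{2.04}$.
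\end{theorem}

By the pigeonhole principle this follows from a statement about the least prime itself.

\begin{theorem}\label{thm:half}
If $q$ is a sufficiently large prime, then more than half of the reduced classes modulo $q$ contain a prime $p\le q^{51/50}$.
\end{theorem}

Earlier work on the conjecture \cite{MT1,BS} either adds a third prime or leaves an exceptional set of classes. The standard route to Theorem \ref{thm:half} combines the half-plane with a zero-density estimate. A density exponent $A$ gives primes up to $q^{A/2+\eps}$ in almost all classes, so that $A=7/3$ from \cite{CGL} gives $q^{7/6+\eps}$, and an analogue of the theorem of Guth and Maynard \cite{GM} would give $q^{15/13+\eps}$. In the parallel problem for intervals, sieve methods find primes in almost all intervals $[y,y+y^{\theta+\eps}]$ with $\theta=1/20$ (Jia \cite{Jia}) and $\theta=1/21.5$ (Li \cite{Li}). Theorem \ref{thm:half} corresponds to $\theta=1/51$, though for a majority of classes rather than almost all.

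Put $x=q^{51/50}$, so that each class contains about $H=x/q$ integers up to $x$. The large sieve shows that a bilinear form $\sum a_mb_n$ with $mn\asymp x$ is evenly spread over the classes when one of its variables is shorter than $H$. We establish two further ranges: a prime variable of size up to $H^{5-\eps}$ (Lemma \ref{lem:small}), and two variables whose ratio is up to $H^{3-\eps}$ (Lemma \ref{lem:central}). In both cases the Cauchy--Schwarz inequality breaks the form into about $q$ small graphs of degree about $H$ on a set of primes, and we count closed walks in these graphs. For the first range the count is elementary. For the second it rests on the spectral gap of a Hecke operator. We then apply the sieve weight $\sum_{d\mid n,\,d\le\sqrt x}\mu(d)$. Because we need only half of the classes, this weight does not have to be a minorant for the primes. It is enough that its absolute value has less mass on the composites outside our two ranges than it has on the primes.

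The proof depends on the preprint \cite{OAI}, which enters only through Lemma \ref{lem:primes}; any fixed zero-free half-plane would serve. (The preprint \cite{Liu} announces a proof of GRH. We have not verified it, and we treat GRH as open.) Our method does not reach the exponent $1+\eps$, since we can count only short walks.

\section{Notation \& Attributions}

From now on $q$ is a large prime and
\[
H=q^{1/50},\qquad x=qH=H^{51}.
\]
We write $e(t)=e^{2\pi it}$, $\E$ for an average over a finite set, $\bar n$ for the inverse of an integer $n$ modulo $q$, and $P^-(n)$ for the least prime factor of $n$. A function $f$ on $\Fq$ is regarded as a $q$-periodic function on $\Z$ with $f(0)=0$. We expand it as $f=\sum_\chi c_f(\chi)\chi$, so that $\sum_\chi|c_f(\chi)|^2=\E|f|^2$. We call $f$ \emph{admissible} if $|f|\le1$ and $c_f(\chi_0)=0$. We fix a smooth $W\ge0$, not identically zero, with support in $[1/2,1]$. Implied constants may depend on $W$ and, unless we say otherwise, on $\eps\in(0,1)$.

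Several ideas come from elsewhere. Traces of graphs defined by prime divisibility were used by Helfgott and Radziwi\l\l{} \cite{HR}, and traces were brought to large value problems in \cite{GM}. Playing a high multiplicity against an upper bound for a trace is the method of Sarnak and Xue \cite{SX}. The sieve follows the pattern of \cite{DFI,Harman,FM}, and the closing pigeonhole argument is the one used in \cite{FR}.

\section{Auxiliary lemmas}

\begin{lemma}\label{lem:primes}
Let $\chi\ne\chi_0$ be a character modulo $q$, let $|t|\le q$ and $\exp(\sqrt{\log q})\le P\le q^2$. For any interval $\mathcal I\subset(P,2P]$,
\[
\sum_{p\in\mathcal I}\chi(p)p^{it}\ll P^{9/10}.
\]
\end{lemma}

\begin{proof}
By \cite{OAI}, $L(s,\chi)\neq0$ for $\Re s>7/8$. Hence $L'/L(s,\chi)\ll\log(q(2+|\Im s|))$ for $\Re s\ge8/9$. Perron's formula gives $\sum_{n\le y}\Lambda(n)\chi(n)n^{it}\ll y^{8/9}(\log q)^3$ for $y\le2q^2$, and partial summation finishes the proof.
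\end{proof}

\begin{lemma}\label{lem:typeI}
Let $g$ be admissible, $D=x^{1/2}H^{1/4}$ and $|a_d|\le1$. Then
\[
\sum_{d\le D}a_d\sum_m g(dm)W\Big(\frac{dm}x\Big)\ll xH^{-1/9}.
\]
\end{lemma}

\begin{proof}
Let $A(s,\chi)=\sum_{d\le D}a_d\chi(d)d^{-s}$ and let $\widetilde W$ be the Mellin transform of $W$. The sum equals
\[
\frac1{2\pi i}\int_{(1/2)}\sum_{\chi\ne\chi_0}c_g(\chi)A(s,\chi)L(s,\chi)\,x^s\,\widetilde W(s)\,ds.
\]
The large sieve gives $\sum_\chi|A(s,\chi)|^4\ll D^2(\log x)^4$ on the line of integration. By \cite[Theorem 10.1]{Mont}, $\sum_{\chi\ne\chi_0}\int_{-T}^T|L(\frac12+it,\chi)|^4dt\ll qT(\log qT)^4$ for $T\ge2$. By H\"older's inequality our sum is therefore $\ll x^{1/2}(D^2q)^{1/4}(\log x)^2=xH^{-1/8}(\log x)^2$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\Lambda\subset\Z^2$ be a lattice of index $\Delta$. The points of $\Lambda$ in $[0,X]\times[0,Y]$ either lie on a line through the origin or are $O(XY/\Delta)$ in number. In particular, $O(1+XY/\Delta)$ of them have coprime coordinates.
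\end{lemma}

\begin{proof}
If there are $n$ points, not all collinear, then their convex hull can be cut into at least $n-2$ triangles, each of area at least $\Delta/2$.
\end{proof}

\begin{lemma}\label{lem:hecke}
Let $Y\ge1$ and let $AB$ be squarefree and prime to $q$. For each prime $p\mid AB$ let $\bw_p\in\mathbb F_p^2$ be a non-zero column vector. Consider the integer $2\times2$ matrices $\gamma$ of determinant $q$ and operator norm at most $Y\sqrt q$ such that the first coordinate of $\gamma\bw_p$ is zero for all $p\mid A$, and the second coordinate is zero for all $p\mid B$. Their number is
\[
\ll Y^{O(1)}\Big(\frac q{AB}+q^{39/64}\Big),
\]
with absolute constants.
\end{lemma}

\begin{proof}
Let $\mathcal O(n)$ be the set of integer matrices of determinant $n$ with upper right entry divisible by $A$ and lower left entry divisible by $B$. The group $\Gamma=\mathcal O(1)$ is conjugate to $\Gamma_0(AB)$ and has covolume $\gg AB$ in $\SL_2(\R)$. Since $\SL_2(\Z)$ maps onto $\SL_2(\Z/AB\Z)$, some $\sigma\in\SL_2(\Z)$ satisfies the congruence conditions of the lemma. The matrices of determinant $q$ satisfying them then form the set $\mathcal O(q)\sigma$.

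The Hecke operator
\[
T_q\phi(u)=\sum_{\gamma\in\Gamma\backslash\mathcal O(q)}\phi(\gamma u/\sqrt q)
\]
on $L^2(\Gamma\backslash\SL_2(\R))$ multiplies constants by $q+1$. On their orthogonal complement it has norm at most $2q^{1/2+7/64}$, by the bound of Kim and Sarnak \cite{Kim}; see \cite{COU} for this formulation.

Let $\mathcal B_Y$ be the set of elements of $\SL_2(\R)$ of norm at most $Y$. Let $\phi_1$ and $\phi_2$ be the sums over left $\Gamma$-translates of the indicator functions of $\mathcal B_{2Y}$ and $\sigma\mathcal B_2$. Both $\Gamma$ and $\sigma^{-1}\Gamma\sigma$ lie in $\SL_2(\Z)$, so the suprema and the integrals of $\phi_1$ and $\phi_2$ are $\ll Y^{O(1)}$. Hence $\langle T_q\phi_1,\phi_2\rangle$ obeys the stated bound. On the other hand, unfolding gives
\[
\langle T_q\phi_1,\phi_2\rangle=\int_{\mathcal B_2}\#\{\gamma\in\mathcal O(q)\sigma:\ \gamma u/\sqrt q\in\mathcal B_{2Y}\}\,du,
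\]
and the integrand is at least the number we want to bound.
\end{proof}

\begin{lemma}\label{lem:cycles}
Fix $r\ge2$, and let $1\le K\le c_rM$ with $c_r>0$ small enough. Let $\mathcal N_r(K)$ count the solutions of
\[
\sum_{i\in\Z/r\Z}\frac{h_i}{p_ip_{i+1}}=0
\]
in primes $p_i\in(M,2M]$ with $p_i\ne p_{i+1}$ and integers $0<|h_i|\le K$. Then $\mathcal N_r(K)\ll_r M(MK)^{r/2}$.
\end{lemma}

\begin{proof}
This is clear for $r=2$. Let $r\ge3$ and argue by induction.

Suppose that some $p_i$ occurs only once. Then $h_{i-1}p_{i+1}+h_ip_{i-1}=h'p_i$ for an integer $|h'|\le4K$, and the two terms involving $p_i$ add up to $h'/(p_{i-1}p_{i+1})$. If $p_{i-1}=p_{i+1}$, then $r\ge4$ and $h_{i-1}=-h_i$. Deleting the two terms shows that there are $\ll MK\,\mathcal N_{r-2}(K)$ such solutions. If $p_{i-1}\ne p_{i+1}$, then $h'\ne0$, and merging the two terms gives a solution counted by $\mathcal N_{r-1}(4K)$. That solution and $h_{i-1}$ determine $p_i$ modulo $p_{i-1}$, hence $p_i$, and hence $h_i$. So there are $\ll K\mathcal N_{r-1}(4K)$ such solutions. Both bounds are acceptable.

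Otherwise there are $v\le r/2$ distinct primes. Fix the $p_i$. For each prime other than $p_1$, let $p_i$ be its first occurrence in $p_1,\dots,p_r$ and mark $h_{i-1}$. Fix the $r-v+1$ unmarked variables. Each prime $p\neq p_1$ must cancel from the denominator of the sum. This determines its marked variable modulo $p$ in terms of the unmarked variables and the marked variables of primes that first occur later. Working backwards, we see that all marked variables are determined. These solutions therefore number $\ll M^vK^{r-v+1}\le K(MK)^{r/2}$.
\end{proof}

Our last auxiliary lemma measures the integers that the bilinear estimates will miss. For $\bt\in\R^k$ and $S\subset\{1,\dots,k\}$ put $t_S=\sum_{i\in S}t_i$ and
\[
\Psi(\bt)=\sum_{S:\ t_S\le51/2}(-1)^{|S|}.
\]
Let $\mathcal R_k$ be the set of $\bt$ with $t_1\ge\dots\ge t_k\ge5$ and $t_1+\dots+t_k=51$ for which no $t_S$ lies in $(24,27)$. Put
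\[
I_k=51\int_{\mathcal R_k}|\Psi(\bt)|\,\frac{dt_1\cdots dt_{k-1}}{t_1\cdots t_k}.
\]

\begin{lemma}\label{lem:numerics}
We have $I_2+I_3+\dots+I_{10}<0.997$.
\end{lemma}

\begin{proof}
On $\mathcal R_k$ exactly one of $S$ and its complement is counted in $\Psi$. So $\Psi=0$ when $k$ is even. Also $\Psi=0$ when $t_1\ge27$, because the sets counted are then exactly the subsets of $\{2,\dots,k\}$. We may thus assume that $k$ is odd and $t_1\le24$. We denote the coordinates by $a\ge b\ge c\ge\cdots$.

\medskip
\noindent\textbf{Case $k=3$.} Here $\Psi=-2$. If we drop the condition $c\ge5$, symmetrize, and use $51=a+b+c$, the integral becomes
\[
\iint_{\substack{a,b\le24\\a+b\ge27}}\frac{da\,db}{ab}
=\frac{\pi^2}6-2\operatorname{Li}_2\Big(\frac19\Big)-\log\frac98\,\log72<0.9126.
\]
In the added region $3\le c\le5$, the variable $a$ runs over an interval of length $(c-3)/2$, and $ab\le576$. So this region contributes at least $\frac{51}{576}(2-3\log\frac53)>0.0413$. Hence $I_3<0.8713$.

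\medskip
\noindent\textbf{Case $k=5$.} Here $\Psi=6-2J$, where $J$ is the number of pairs of coordinates with sum at least $27$. Any two such pairs meet, so $J\le4$, and we need only consider $J=0,1,2,4$. Note that $1/(abcde)$ is a convex function.

If $J=0$, then $a+b\le24$. The region lies in the simplex with vertices
\[
(\tfrac{51}5,\dots,\tfrac{51}5),\quad(15,9,9,9,9),\quad(12,12,9,9,9),\quad(12,12,12,\tfrac{15}2,\tfrac{15}2),\quad(12,12,12,12,3),
\]
whose volume is $243/40$. The mean of $1/(abcde)$ over the vertices is less than $1/90000$. By convexity the contribution is at most $6\cdot51\cdot\frac{243}{40}/90000<0.0207$.

If $J=1$, then $a+b\ge27$ and $a+c\le24$. The region is the part with $e\ge5$ of the simplex with vertices
\[
(\tfrac{27}2,\tfrac{27}2,8,8,8),\ \ (16,11,8,8,8),\ \ (\tfrac{27}2,\tfrac{27}2,\tfrac{21}2,\tfrac{27}4,\tfrac{27}4),\ \ (\tfrac{27}2,\tfrac{27}2,\tfrac{21}2,\tfrac{21}2,3),\ \ (21,21,3,3,3),
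\]
whose volume is $1875/128$. The region has nine vertices. Six of them have $c+d+e=24$ and $abcde>80000$, namely the first three above and
\[
(\tfrac{27}2,\tfrac{27}2,\tfrac{19}2,\tfrac{19}2,5),\quad(\tfrac{29}2,\tfrac{25}2,\tfrac{19}2,\tfrac{19}2,5),\quad(\tfrac{27}2,\tfrac{27}2,\tfrac{21}2,\tfrac{17}2,5).
\]
The others are $(18,18,5,5,5)$, $(19,17,5,5,5)$ and $(17,17,7,5,5)$. The inequality
\[
\frac1{abcde}\le\frac{33-c-d-e}{720000}
\]
holds at all nine, and hence throughout the region. Its right side is positive on the simplex and equals $1/60000$ at the centroid. The contribution is at most $4\cdot51\cdot\frac{1875}{128}/60000<0.0499$.

If $J=2$, then $a+c\ge27$ and $a+d\le24$. For given $d,e$, the pairs $(a,c)$ fill an area of at most $(21-2d-e)_+^2/4$. Integrating over $d\ge e\ge5$, we find that the volume is at most $9/2$. Since $27/2\le a\le19$ and $d+e\le14$, we have
\[
abcde\ge a(27-a)\cdot(24-d-e)de\ge152\cdot350=53200.
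\]
The contribution is at most $2\cdot51\cdot\frac92/53200<0.0087$.

If $J=4$, then $27-e\le a\le24$. The volume is
\[
\int_5^8\int_{27-e}^{24}\frac{(51-a-4e)_+^2}{12}\,da\,de=\frac{9^4}{432}-\frac{7^4}{576}<11.02,
\]
and $abcde\ge125\,a(36-a)\ge36000$. The contribution is less than $0.0313$.

Adding the four bounds gives $I_5<0.1106$.

\medskip
\noindent\textbf{Cases $k=7$ and $k=9$.} The proportion of $j$-element sets counted in $\Psi$ does not increase with $j$. Partial summation therefore gives $|\Psi|\le\binom{k-1}{(k-1)/2}$. The volume of $\mathcal R_k$ is at most $(51-5k)^{k-1}/(k!\,(k-1)!)$, and $t_1\cdots t_k\ge5^{k-1}(56-5k)$. This gives $I_7<0.0144$ and $I_9<0.0001$.

\medskip
The total is less than $0.8713+0.1106+0.0144+0.0001=0.9964$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:half}}

We begin with the bilinear estimate for a short prime variable.

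\begin{lemma}\label{lem:small}
Let $g$ be admissible, let $\exp(\sqrt{\log x})\le M\le H^{5-\eps}$ and put $N=x/M$. For any interval $\mathcal I\subset(M,2M]$,
\[
\sum_{n\le N}\Big|\sum_{p\in\mathcal I}g(pn)\Big|^2\ll NM^2\big(M^{-1/5}+H^{-\eps/10}\big).
\]
\end{lemma}

\begin{proof}
Let $U\ge0$ be an even Schwartz function with $U\ge1$ on $[0,1]$, whose Fourier transform $\widehat U$ is supported in $[-1,1]$. Insert the weight $U(n/N)$, sum over all $n\in\Z$ and expand the square. The terms $p=p'$ contribute $O(NM)$. We sort the others by the class $y$ of $npp'$ modulo $q$. With $K=q/N=M/H$, Poisson summation shows that they contribute
\[
\sum_{y\bmod q}\ \sum_{p\ne p'}g(y\overline{p'})\,\overline{g(y\bar p)}\,\Big(\frac{\widehat U(0)}K+E_y(p,p')\Big),
\qquad
E_y(p,p')=\frac1K\sum_{0<|h|\le K}\widehat U\Big(\frac hK\Big)e\Big(\frac{hy\,\overline{pp'}}q\Big).
\]
By Parseval's identity and Lemma \ref{lem:primes}, $\sum_y|\sum_pg(y\bar p)|^2\ll qM^{9/5}$. So the term $\widehat U(0)/K$ contributes $O(NM^{9/5})$. If $K<1$ there is nothing more to do.

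Otherwise set $E_y(p,p)=0$, so that $E_y$ is a real symmetric matrix. The remaining contribution is $\ll M\sum_y\|E_y\|$. When we expand $\tr E_y^{10}$ and average over $y$, only the terms with
\[
\sum_{i\in\Z/10\Z}h_i\,\overline{p_ip_{i+1}}\equiv0\pmod q
\]
survive. Multiplying by $p_1\cdots p_{10}$ turns the left side into an integer of size $O(KM^8)=O(H^{44})$. As $q=H^{50}$, this integer is zero. Lemma \ref{lem:cycles} now gives
\[
\E_y\|E_y\|^{10}\le\E_y\tr E_y^{10}\ll K^{-10}M(MK)^5=MH^5\le H^{10-\eps}.
\]
Hence $M\sum_y\|E_y\|\ll MqH^{1-\eps/10}=NM^2H^{-\eps/10}$.
\end{proof}

Next comes the estimate for two variables close to $\sqrt x$.

\begin{lemma}\label{lem:central}
Fix $C\ge1$. Suppose that $x/C\le MN\le Cx$ and $H^\eps\le N/M\le H^{3-\eps}$. Let $|a_m|,|b_n|\le1$ be supported on those integers in $[M,CM]$ and $[N,CN]$, respectively, that have no prime factor $\le H^4$. Put $A(\chi)=\sum a_m\chi(m)$ and $B(\chi)=\sum b_n\chi(n)$, and suppose that $|A(\chi)|\le MH^{-1/4}$ for all $\chi\ne\chi_0$. Then, for some $\delta=\delta(\eps)>0$,
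\[
\sum_{\chi\ne\chi_0}|A(\chi)B(\chi)|^2\ll_C x^{2-\delta}.
\]
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small absolute constant, and set
\[
K=H^{\eps/10},\qquad Z=K^\eta,\qquad V=\frac{ZN}K,\qquad L=\frac VM,\qquad D=\frac{V^2}{qL}\asymp\frac{ZH}K.
\]
Then
\begin{equation}\label{eq:sizes}
K^9\le L\le H^{3-\eps}\ll D^3.
\end{equation}
Let $\cK$ and $\cL$ be the sets of primes in $(K,2K]$ and $(L,2L]$. They are disjoint, and their elements divide no integer in the supports of $a_m$ and $b_n$. A non-zero integer of size $x^{O(1)}$ has $O(1)$ prime factors in $\cL$. The exponents in all factors $Z^{O(1)}$ below are absolute.

\medskip
\noindent\textbf{Step 1.} \textit{Passage from products to ratios.}

\smallskip
For $s\in\Fq$ let $F(s)=\sum_{n\equiv sm\,(q)}\overline{a_m}\,b_n$ and $F_0=F-\E F$. Then $\E F\ll H$ and $\sum_sF(s)\chi(s)=\overline{A(\chi)}B(\chi)$. So the sum in the lemma equals $(q-1)\sum_s|F_0(s)|^2$.

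Let $r(s)$ be the number of pairs of positive integers $m\le CM$, $n\le CN$ with $n\equiv sm\pmod q$. Call $s$ exceptional if $r(s)>C_1H$, where $C_1$ is a large constant. By Lemma \ref{lem:lattice} the pairs belonging to an exceptional $s$ are proportional. The equation $mn'=m'n$ has $O(x\log x)$ solutions in our ranges, so
\[
\sum_{s\text{ exceptional}}|F_0(s)|^2\ll x\log x,\qquad\sum_{s\text{ exceptional}}|F_0(s)|\ll\frac{x\log x}H.
\]
Let $f(s)=0$ for exceptional $s$ and $f(s)=\overline{F_0(s)}/(C_2H)$ otherwise, with a constant $C_2$ so large that $|f|\le1$. The hypothesis on $A(\chi)$ gives
\begin{equation}\label{eq:coeff}
c_f(\chi)\ll H^{-1/4}\qquad\text{for every }\chi,\text{ including }\chi_0.
\end{equation}
Consequently
\[
q\sum_s|F_0(s)|^2\ll x|T|+x^2H^{-1/4},\qquad\text{where}\quad T=\sum_sF(s)f(s)=\sum_{m,n}\overline{a_m}\,b_nf(n\bar m).
\]
It remains to show that $T\ll xZ^{-1/3}$.

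\medskip
\noindent\textbf{Step 2.} \textit{Creating a linear relation between $n$ and two values of $m$.}

\smallskip
For any integer $n\in[N,CN]$ and any class $u$ modulo $n$, put
\[
S(n,u)=\sum_{\substack{k\in\cK,\ \ell\in\cL,\ m\\ku\equiv\ell m\ (n)}}\overline{a_m}\,f(n\bar m).
\]
If $b_n\ne0$ then every $k\in\cK$ is invertible modulo $n$. Thus $|\cK||\cL|\,T=\sum_nb_n\sum_uS(n,u)$, and
\[
(|\cK||\cL||T|)^2\ll N^2\sum_{N\le n\le CN}\ \sum_{u\bmod n}|S(n,u)|^2.
\]
Expand the square, with variables $k,\ell,m$ and $k',\ell',m'$, and write $v=\ell m$, $v'=\ell'm'$. Note that $v,v'\le2CV<N$, that $v$ determines $\ell$ and $m$, and that $k\nmid v$.

If $k=k'$, then $v=v'$ and there is at most one $u$. These terms contribute $O(NKV)$ to the double sum. If $k\ne k'$, there is exactly one $u$ when $n\mid k'v-kv'$, and none otherwise. In the former case
\[
k'v-kv'=hn,\qquad0<|h|\ll Z.
\]
With $z\equiv v'\bar v$ we then have, modulo $q$,
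\[
n\bar m\equiv\bar h\ell(k'-kz),\qquad n\overline{m'}\equiv\bar h\ell'(k'\bar z-k).
\]

Fix $h,k',v,v'$. Since $(v',h)=1$, the requirement that $n$ be an integer in $[N,CN]$ confines $k$ to a progression of difference $|h|$ in $(K,2K]$. The Fourier transform of its indicator function is at most $\min(2K,\|h\theta\|^{-1})$ in absolute value. This majorant does not depend on $v,v'$, and its integral over $[0,1]$ is $O(\log x)$. We detect the progression by Fourier inversion and then fix the worst $h,k',\theta$. With $\xi_k=e(k\theta)\mathbf 1_{k\ne k'}$, define functions on $\cK$ by
\[
\alpha_{z,\ell}(k)=f\big(\bar h\ell(k'-kz)\big),\qquad\beta_{z,\ell'}(k)=\overline{\xi_k}\,f\big(\bar h\ell'(k'\bar z-k)\big),
\]
and write $\langle\alpha,\beta\rangle=\E_{k\in\cK}\alpha(k)\overline{\beta(k)}$. We obtain
\[
|T|^2\ll x^2(\log x)^5\Big(\frac1Z+\frac Z{V^2}\Sigma\Big),\qquad\Sigma=\sum_{\ell,m,\ell',m'}|\langle\alpha_{z,\ell},\beta_{z,\ell'}\rangle|,
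\]
where $m,m'$ run over the support of $a_m$. So it suffices to prove that $\Sigma\ll V^2Z^{-2}$.

The terms with $(v,v')>1$ have $\ell=\ell'$ or $(m,m')>H^4$, and contribute $O(V^2/L)$. Let
\[
\Lambda_z=\{(v,v')\in\Z^2:v'\equiv zv\ (\mathrm{mod}\ q)\},
\]
and call $z\in\Fq$ \emph{regular} if $\Lambda_z$ has no non-zero vector shorter than $\sqrt q/Z$. Only $O(q/Z^2)$ classes $z$ are not regular. By Lemma \ref{lem:lattice} each accounts for $O(V^2/q)$ coprime pairs, so these terms are also acceptable.

Let $G_z(\ell,\ell')$ be the number of coprime pairs $(v,v')\in\Lambda_z\cap[1,2CV]^2$ with $\ell\mid v$ and $\ell'\mid v'$. It vanishes for $\ell=\ell'$. By averaging over all partitions $\cL=\cL_1\sqcup\cL_2$, we may restrict to $\ell\in\cL_1$ and $\ell'\in\cL_2$ for one partition, at the cost of a factor $4$. From now on $G_z$ is a matrix indexed by $\cL_1\times\cL_2$. Since $\sum_{z,\ell,\ell'}G_z(\ell,\ell')\ll V^2$, the Cauchy--Schwarz inequality reduces our task to proving that
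\begin{equation}\label{eq:goal}
\sum_{z\text{ regular}}\ \sum_{\ell\in\cL_1,\ \ell'\in\cL_2}G_z(\ell,\ell')\,|\langle\alpha_{z,\ell},\beta_{z,\ell'}\rangle|^2\ll V^2Z^{-4}.
\end{equation}

\medskip
\noindent\textbf{Step 3.} \textit{The functions $\alpha_{z,\ell}$ are nearly orthogonal: if $\rho_z=\E_{\ell_1,\ell_2\in\cL}|\langle\alpha_{z,\ell_1},\alpha_{z,\ell_2}\rangle|^2$, then}
\begin{equation}\label{eq:orth}
\E_{z\in\Fq}\,\rho_z\ll K^{-1/6}.
\end{equation}

\smallskip
Fix $\ell_1,\ell_2$ and put $\psi(y)=f(\bar h\ell_1(k'-y))\overline{f(\bar h\ell_2(k'-y))}$ for $y\in\Fq$. The inner product equals $\E_k\psi(kz)$. By Parseval's identity and Lemma \ref{lem:primes},
\[
\E_z|\E_k\psi(kz)|^2\le|\E\psi|^2+O(K^{-1/6}).
\]
Moreover $\E\psi=\sum_\chi|c_f(\chi)|^2\chi(\ell_1)\overline{\chi(\ell_2)}+O(1/q)$. The mean square of the last sum over $\ell_1,\ell_2$ is
\[
\sum_{\chi,\chi'}|c_f(\chi)|^2|c_f(\chi')|^2\,\big|\E_{\ell\in\cL}\chi(\ell)\overline{\chi'(\ell)}\big|^2\ll H^{-1/2}+L^{-1/6},
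\]
by \eqref{eq:coeff} for $\chi=\chi'$ and by Lemma \ref{lem:primes} for $\chi\ne\chi'$. This proves \eqref{eq:orth}.

\medskip
\noindent\textbf{Step 4.} \textit{The graphs have few closed walks: if $\tau_j(z)=\tr(G_zG_z^T)^j$, then}
\begin{equation}\label{eq:walks}
\sum_{z\text{ regular}}\tau_3(z)\ll Z^{O(1)}qD^6.
\end{equation}

\smallskip
View $G_z$ as a bipartite multigraph, so that $\tau_j$ counts the closed walks of length $2j$ starting in $\cL_1$. Lemma \ref{lem:lattice}, applied to sublattices of $\Lambda_z$, shows that degrees are $O(D)$ and edge multiplicities are $O(1+D/L)$. So there are $O(\mu)$ closed walks of length $2$ at each vertex, where $\mu=D+D^2/L$.

Let $\kappa_j(z)$ be the number of walks counted by $\tau_j(z)$ whose $2j$ vertices are distinct. If a closed walk of length $4$ or $6$ repeats a vertex, then two visits to it are two steps apart. Hence $\tau_j\le\kappa_j+O(\mu\tau_{j-1})$ for $j=2,3$, while $\tau_1\ll L\mu$. By \eqref{eq:sizes},
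\[
\tau_3\ll\kappa_3+\mu\kappa_2+L\mu^3\ll\kappa_3+D^2\kappa_2+D^6.
\]
It is therefore enough to show that $\sum_{z\text{ regular}}\kappa_j(z)\ll Z^{O(1)}qD^{2j}$ for $j=2,3$.

For regular $z$, a reduced basis gives $\Lambda_z=\gamma_z\Z^2$ with $\det\gamma_z=q$ and $\|\gamma_z\|\ll Z\sqrt q$. Distinct $z$ give distinct $\gamma_z$. Every edge comes from a vector $\gamma_z\bw$, where $\bw\in\Z^2$ is primitive and $|\bw|\ll R:=ZV/\sqrt q$. Note that $R^2=Z^2LD$.

Consider a walk with distinct vertices $\ell_1,\dots,\ell_{2j}$, in which $\bw_i$ corresponds to the edge from $\ell_i$ to $\ell_{i+1}$. One row of $\gamma_z$, the first for odd $i$ and the second for even $i$, annihilates both $\bw_{i-1}$ and $\bw_i$ modulo $\ell_i$. This row is non-zero modulo $\ell_i$, so
\begin{equation}\label{eq:det}
\ell_i\mid\det(\bw_{i-1},\bw_i).
\end{equation}
Now fix all the $\ell_i$ and $\bw_i$. We have $\ell_1\cdots\ell_{2j}\ll H^{18}=q^{9/25}$, and $9/25<25/64$. So by Lemma \ref{lem:hecke} the number of possible $z$ is $\ll Z^{O(1)}q/(\ell_1\cdots\ell_{2j})$.

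The sum of $1/\ell_i$ subject to \eqref{eq:det} is $O(1)$ if $\bw_i=\pm\bw_{i-1}$, and $O(1/L)$ otherwise. The number of tuples $(\bw_i)$ for which the second alternative occurs exactly $s$ times is $O(R^{2\max(s,1)})$. Therefore
\[
\sum_{z\text{ regular}}\kappa_j(z)\ll Z^{O(1)}q\big(R^2+(R^2/L)^{2j}\big)\ll Z^{O(1)}q\,(LD+D^{2j}).
\]
Since $LD\ll D^4$, this proves \eqref{eq:walks}.

\medskip
\noindent\textbf{Step 5.} \textit{Proof of \eqref{eq:goal}.}

\smallskip
Fix $z$. Let $P$ and $Q$ be the matrices whose rows are the vectors $\alpha_{z,\ell}\otimes\overline{\alpha_{z,\ell}}$ ($\ell\in\cL_1$) and $\beta_{z,\ell'}\otimes\overline{\beta_{z,\ell'}}$ ($\ell'\in\cL_2$), written in an orthonormal basis. All rows have norm at most $1$. The matrix $X=PP^*$ is positive semidefinite, with entries $|\langle\alpha_{z,\ell_1},\alpha_{z,\ell_2}\rangle|^2$. So $\tr X\le L$ and $\tr X^2\le L^2\rho_z$.

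The inner sum in \eqref{eq:goal} equals $\tr(G_z^TPQ^*)$. By the Cauchy--Schwarz inequality and H\"older's inequality for traces, this is at most
\[
L^{1/2}\big(\tr G_zG_z^TX\big)^{1/2}\le L^{1/2}\big(\tau_3(z)\cdot\tr X\cdot\tr X^2\big)^{1/6}\le L\,\tau_3(z)^{1/6}\rho_z^{1/6}.
\]
Sum over regular $z$, using H\"older's inequality, \eqref{eq:orth} and \eqref{eq:walks}. The left side of \eqref{eq:goal} is
\[
\ll Z^{O(1)}qLD\,K^{-1/36}=V^2Z^{O(1)}K^{-1/36},
\]
which is $O(V^2Z^{-4})$ once $\eta$ is small enough.
\end{proof}

We now introduce the sieve weight
\[
\Phi(n)=\sum_{\substack{d\mid n\\d\le\sqrt x}}\mu(d).
\]

\begin{lemma}\label{lem:sieve}
If $g$ is admissible, then
\[
\sum_{P^-(n)>H^{5-\eps}}\Phi(n)g(n)W\Big(\frac nx\Big)\ll\frac x{(\log x)^2}.
\]
\end{lemma}

\begin{proof}
Put $P_0=\exp(\sqrt{\log x})$. We first bound the corresponding sum over $P^-(n)>P_0$. Open $\Phi$, write $n=dm$, and detect the condition $P^-(m)>P_0$ by summing $\mu(r)$ over the divisors $r$ of $m$ composed of primes $\le P_0$. By Rankin's trick with exponent $1/\log P_0$, the terms with $r>H^{1/4}$ contribute
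\[
\ll x(\log x)\,H^{-1/(4\log P_0)}\prod_{p\le P_0}\Big(1+\frac3p\Big)\ll\frac x{(\log x)^2}.
\]
In the other terms the product $dr\le x^{1/2}H^{1/4}$ determines $d$ and $r$, so Lemma \ref{lem:typeI} applies.

It remains to bound the sum over $n=pm$ with $P_0<p\le H^{5-\eps}$ and $P^-(m)\ge p$. Put $\Delta=(\log x)^{-4}$, and cut the range of $p$ into $O((\log x)^5)$ intervals $(M,M']$ with $M'\le(1+\Delta)M$. For $p\nmid m$ we have $\Phi(pm)=\sum\mu(d)$, the sum being over $d\mid m$ with $\sqrt x/p<d\le\sqrt x$.

For $p\in(M,M']$ we make three replacements in turn: $P^-(m)\ge p$ by $P^-(m)>M'$, then $\sqrt x/p$ by $\sqrt x/M$, and then $W(pm/x)$ by $W(Mm/x)$. The first affects only integers with two prime factors in the same interval. The second affects only divisors $d$ in a range of relative length $\Delta$. The third changes the weight by $O(\Delta)$. Since $|\Phi|$ is at most the divisor function $\tau$, the total error is $O(\Delta x\log x\log\log x)$, which is acceptable.

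After these replacements each interval contributes
\[
\ll\sum_{m\le x/M}\tau(m)\Big|\sum_{M<p\le M'}g(pm)\Big|\ll x(\log x)^2\big(P_0^{-1/10}+H^{-\eps/20}\big),
\]
by the Cauchy--Schwarz inequality and Lemma \ref{lem:small}. Summing over the intervals completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:half}]
If the theorem fails for $q$, there is a set of exactly $(q-1)/2$ reduced classes containing no prime $p\le x$. Let $g=-1$ on these classes and $g=1$ on the other reduced classes. Then $g$ is admissible, and $g(p)=\Phi(p)=1$ for every prime $p\in[x/2,x]$. So the primes contribute $(1+o(1))\mathcal X$ to the sum in Lemma \ref{lem:sieve}, where
\[
\mathcal X=\frac x{\log x}\int W(t)\,dt.
\]
We show that the composite numbers cannot cancel this.

A composite $n$ in the sum has the form $p_1\cdots p_k$ with $p_1\ge\dots\ge p_k>H^{5-\eps}$. For small $\eps$ we have $2\le k\le10$. Writing $p_i=H^{t_i}$, we have $\Phi(n)=\Psi(\bt)$ and $t_1+\dots+t_k=51+O(1/\log x)$. Cut $(5-\eps,\infty)$ into intervals of length $\eps$. This sorts the vectors $\bt$ into $O_\eps(1)$ boxes. Call a box \emph{central} if
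\begin{enumerate}
\item[(i)] its $k$ sides are distinct intervals;
\item[(ii)] no $t_S$ takes the value $51/2$ on it;
\item[(iii)] there is a set $S$ such that $24+\eps\le t_S\le51/2-\eps$ throughout the box.
\end{enumerate}

\medskip
\noindent\textbf{Central boxes.} By (ii), $\Psi$ is constant on such a box. Cut the range of each $p_i$ into dyadic pieces, and discard the choices of pieces that contain no product in $[x/2,x]$. Remove the weight $W(n/x)$ by Mellin inversion on the imaginary axis. This twists each prime by $p^{-it}$, and the range $|t|>q$ is negligible.

Group the primes with $i\in S$ into one variable and the other primes into a second. We obtain sums $\sum a_mb_ng(mn)$ with $m\asymp M$, $n\asymp N$ and $MN\asymp x$. By (i) we have $|a_m|,|b_n|\le1$, and by (iii) we have $H^{2\eps}\ll N/M\ll H^{3-2\eps}$. Moreover $A(\chi)$ is a product of sums over primes exceeding $H^4$, so Lemma \ref{lem:primes} gives $A(\chi)\ll MH^{-2/5}$ for $\chi\ne\chi_0$. Thus Lemma \ref{lem:central} applies, and
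\[
\Big|\sum_{m,n}a_mb_ng(mn)\Big|=\Big|\sum_{\chi\ne\chi_0}c_g(\chi)A(\chi)B(\chi)\Big|\le\Big(\sum_{\chi\ne\chi_0}|A(\chi)B(\chi)|^2\Big)^{1/2}\ll x^{1-\delta/2}.
\]
Hence the central boxes contribute $o(\mathcal X)$.

\medskip
\noindent\textbf{The other boxes.} Here we use only $|g|\le1$, and the constants in $O(\eps)$ are absolute. Consider first those $n$ for which $\bt$ lies within $20\eps$ of one of the hyperplanes
\[
t_i=t_j\ \ (i\neq j),\qquad t_i=5,\qquad t_S=24,\qquad t_S=51/2,\qquad t_S=27.
\]
By the prime number theorem they contribute at most $(O(\eps)+o(1))\mathcal X$. For every other $n$ outside the central boxes, rescaling $\bt$ to have sum $51$ gives a point of $\mathcal R_k$ and does not change $\Psi$. By the prime number theorem again, these $n$ contribute at most $(I_2+\dots+I_{10}+o(1))\mathcal X$ in absolute value.

\medskip
By Lemma \ref{lem:numerics}, the sum in Lemma \ref{lem:sieve} is therefore at least $(0.003-O(\eps)-o(1))\mathcal X$. If $\eps$ is a small enough absolute constant and $q$ is large, this contradicts Lemma \ref{lem:sieve}.
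\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal P\subset\Fq$ be the set of classes containing a prime $p\le q^{51/50}$. By Theorem \ref{thm:half}, both $\mathcal P$ and $a\mathcal P^{-1}$ have more than $(q-1)/2$ elements. A common element gives primes $p_1,p_2\le q^{51/50}$ with $p_1p_2\equiv a\pmod q$.
\end{proof}

\end{document}
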